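# Hypothesis Testing in Dense High-Dimensional Models: Tree Moments Determine What Is Testable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which hypotheses can be tested without sparsity when the dimension $p$ exceeds the sample size $n$ by a polynomial factor. The answer is a family of moment conditions indexed by trees. A moment with $k$ edges can be estimated once $n\gg p^{k/(k+1)}$, and we prove that no procedure does better than these moments. For any two models with a low-dimensional signal in an unknown orientation, we find the exact asymptotic power of the best test. The models may be nonlinear and the signal may be non-Gaussian. For composite hypotheses, we give a necessary and sufficient condition for robust testability. As an application, we obtain the exact limiting minimax error for a linear functional in a dense linear model with unknown covariance.

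## 1 Introduction

Most methods of high-dimensional inference assume that some unknown vector is sparse. Consider the linear model

$$y_i=x_i^\top\beta+\varepsilon_i,\qquad i=1,\dots,n,\tag{1.1}$$

with $x_i\in\mathbb R^{p+1}$ and $p\gg n$, and the hypothesis

$$H_0:\ a^\top\beta=g_0 .\tag{1.2}$$

Zhu and Bradic (2018) split $x_i$ into a component $z_i$ along $a$ and a remainder $w_i\in\mathbb R^p$, and they turn (1.2) into a moment condition. Their test allows a dense $\beta$. It requires either a known covariance or a sparse regression of $z_i$ on $w_i$. Their work raises two questions. What can be tested when nothing is sparse? And do moment conditions exhaust what the data can tell us?

This article answers both questions for $n\le p^{1-c}$, with any fixed $c>0$, and for general models. We observe independent copies of $(u,w)$. The *label* $u$ has fixed dimension; in (1.1) it is $(y,z)$. The features $w\in\mathbb R^p$ have no preferred basis. To form a *tree moment*, place an independent observation at each vertex of a tree, multiply the inner products of the features along the edges, weight by a function of the labels, and take the expectation.

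Our main result, Theorem 2, concerns two models whose features consist of a low-dimensional signal and Gaussian noise, mixed by an unknown rotation. The best level-$\alpha$ test has power

$$\Phi(D_n-z_\alpha)+o(1),$$

where $D_n$ is an explicit weighted distance between the tree moments of the two models. The bound holds for all tests, with no computational restriction, and covers local as well as fixed alternatives. It follows that the sample size needed to separate two fixed models is of order

$$1,\quad p^{1/2},\quad p^{2/3},\quad p^{3/4},\ \dots,$$

or else at least $p^{1-o(1)}$. The exponent is read off from the smallest tree on which the models differ.

Theorem 3 treats composite hypotheses, whose members need only satisfy moment bounds. When $p^{k/(k+1)}\ll n\ll p^{(k+1)/(k+2)}$, a hypothesis is robustly testable if and only if finitely many tree moments with at most $k$ edges separate it from the alternative. For (1.2), the limiting minimax error in this range equals the worst-case error of $k+1$ Chebyshev iterations on the population normal equations.

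### 1.1 Relation to existing literature

Cai and Guo (2017) give minimax results for (1.2) with sparse $\beta$. Bradic, Fan and Zhu (2022) do so for one coefficient with dense $\beta$ and a sparse precision row.

Without sparsity, earlier results concern particular functionals of linear or generalized linear models. Verzelen and Gassiat (2018) show that the signal-to-noise ratio cannot be estimated consistently when $p\ge n^{1+c}$ and the covariance is unknown. Chen, Liu and Mukherjee (2024) obtain consistent estimates of coefficients when $p\asymp n$. Lu (2026) finds the minimax rate for $a^\top\beta$ when $p/n$ stays in a compact subset of $(1,\infty)$.

The closest work is Kong and Valiant (2018). They estimate the noise variance with U-statistics indexed by paths, and show that accuracy $\epsilon$ takes $p^{1-\Theta(1/\log(1/\epsilon))}$ observations. Related statistics appear in Robins et al. (2008). Our Theorem 1 extends their use from paths to trees. Our main contribution is the converse, which has two distinctive features.

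- It covers all pairs of signal distributions at once and gives the exact power. In spirit it is a high-dimensional counterpart of the canonical tester of Valiant (2011) for discrete distributions.
- It turns a bound for low-degree polynomials into a bound for all tests. The polynomial bound uses a recursion of Rush et al. (2023), which builds on Schramm and Wein (2022); see also Skeja et al. (2026). Hsieh et al. (2026) derive statistical consequences of such bounds under a product null. Here both hypotheses carry a signal, and each may be easy to distinguish from pure noise.

We borrow three further ideas. Trees appear as the leading low-degree terms in Montanari and Wein (2025). Lemma 5 is a cavity expansion in the sense of Talagrand (2011). Lemma 7 uses a backward heat flow, as in Erdős et al. (2010). It replaces the Gaussian approximation of a Wishart matrix, which holds in total variation only for $p\gg n^3$ (Bubeck et al., 2016).

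### 1.2 Notation and organization of the article

We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_r$ for the $L^r$ norm of a random variable. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$. A tree $T$ is identified with its edge set, so $|T|$ is its number of edges. Its vertex set is $V(T)$. The set of trees on $\{0,\dots,j\}$ is $\mathcal T_j$.

Section 2 introduces tree moments and their estimators. Section 3 states the optimality results, and Section 4 gives applications. Appendix A contains the proofs.

## 2 Testing with tree moment conditions

Let $(u_i,w_i)$ be independent with law $P$. For $T\in\mathcal T_j$ and functions $f=(f_0,\dots,f_j)$ of the label, define

$$t_P(T,f)=E\Big[\prod_{i=0}^j f_i(u_i)\prod_{\{i,l\}\in T}w_i^\top w_l\Big].\tag{2.1}$$

We also use the conditional version

$$t_P^T(u_0,\dots,u_j)=E\Big[\prod_{\{i,l\}\in T}w_i^\top w_l\ \Big|\ u_0,\dots,u_j\Big].$$

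The moment $E[z(y-zg_0)]$ of Zhu and Bradic corresponds to the tree with no edges. One edge gives $\|E[yw]\|^2$. Paths give $E[zw]^\top(E[ww^\top])^{j-1}E[yw]$. Trees with branches capture non-Gaussian structure.

To estimate (2.1), split the sample into $j+1$ blocks of size $\lfloor n/(j+1)\rfloor$, one for each vertex. Let $\hat t(T,f)$ be the average of the integrand over all choices of one observation per block. Summing from the leaves to the root computes it in $O(np)$ operations.

**Theorem 1.** *Let $T\in\mathcal T_j$ and $n>j$. Suppose that at every vertex $i$,*

$$\sup_{\|v\|=1}E\big[f_i(u)^2(v^\top w)^{2\deg(i)}\big]\le K.\tag{2.2}$$

*Then $\hat t(T,f)$ is unbiased, and*

$$\operatorname{Var}\hat t(T,f)\le C_jK^{j+1}\Big(\frac1n+\frac{p^j}{n^{j+1}}\Big).$$

Thus any condition on moments with at most $k$ edges can be checked once $n\gg p^{k/(k+1)}$. No knowledge of the covariance is needed.

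## 3 Optimality of tree moment conditions

### 3.1 The power envelope

Let $P$ be a law of $(u,h)$ with $h\in\mathbb R^d$. For $p\ge d$ and an orthogonal $p\times p$ matrix $O$, let $P_{p,O}$ be the law of $(u,w)$, where

$$w=O\binom{h}{g},\qquad g\sim\mathcal N(0,I_{p-d})\ \text{ independent of }(u,h).\tag{3.1}$$

This form includes linear, generalized linear and multi-index models with isotropic or spiked Gaussian designs. It also includes factor models and finite Gaussian location mixtures with isotropic noise.

The laws $P$ and $P_{p,O}$ have the same tree moments. Indeed, expand $\prod_T(h_i^\top h_l+g_i^\top g_l)$. Any nonempty set of $g$-edges has a leaf, so its term has conditional mean zero.

**Assumption 1.** (i) $n\to\infty$ and $n\le p^{1-c}$ for a fixed $c>0$. (ii) The laws $P$ and $Q$ may depend on $n$. They have the same fixed dimension $d$ and the same label distribution $\mu$. (iii) For every $r$, the moments $E_P\|h\|^r$ and $E_Q\|h\|^r$ are bounded in $n$.

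Fix an integer $J\ge1/c$ and put

$$D_n^2=\sum_{j=1}^J\frac{n^{j+1}}{(j+1)!\,p^j}\sum_{T\in\mathcal T_j}\big\|t_P^T-t_Q^T\big\|^2_{L^2(\mu^{j+1})}.\tag{3.2}$$

Let $\pi_n(\alpha)$ be the supremum of $\inf_O E_{P_{p,O}}\phi$ over all tests $\phi$ based on $n$ observations with $\sup_O E_{Q_{p,O}}\phi\le\alpha$. Let $\bar P_n$ and $\bar Q_n$ be the laws of the sample when a single $O$ is drawn from Haar measure.

**Theorem 2.** *Under Assumption 1, for every $\alpha\in(0,1)$,*

$$\pi_n(\alpha)=\Phi(D_n-z_\alpha)+o(1),\qquad \mathrm{TV}(\bar P_n,\bar Q_n)=2\Phi(D_n/2)-1+o(1).$$

The envelope is attained by a weighted sum of empirical tree moments, given in (A.1).

For fixed laws, the first nonzero term of (3.2) dominates. This gives the following classification. The case $k=0$, in which the label distributions differ, needs only a bounded sample size.

**Corollary 1.** *Let $P$ and $Q$ be fixed, with the same label distribution and all moments of $h$ finite. Let $k$ be the least number of edges of a tree with $t_P^T\ne t_Q^T$. Then, as $n,p\to\infty$,*

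$$\pi_n(\alpha)\to\alpha\ \text{ if }\ n\ll p^{k/(k+1)},\qquad \pi_n(\alpha)\to1\ \text{ if }\ n\gg p^{k/(k+1)}.$$

*If there is no such tree, then $\pi_n(\alpha)\to\alpha$ whenever $n\le p^{1-c}$.*

### 3.2 Composite hypotheses

A hypothesis $\mathcal H$ is a nonempty set of laws of $(u,w)$, in which the dimension of $w$ may vary. We call it *dense* if $P\in\mathcal H$ implies $P_{p,O}\in\mathcal H$ for all admissible $p$ and $O$. In words, it is closed under rotating the features and adding irrelevant ones. Its members need not have a low-dimensional signal.

For two laws of the same dimension, let

$$\operatorname{dist}_k(P,P')=\inf\Big\{E\big(\|u-u'\|\wedge1\big)+\sup_{\|v\|=1}\|v^\top(w-w')\|_{2k+2}\Big\},$$

where the infimum is over couplings. Let $\mathcal H^\epsilon(p)$ consist of the laws of dimension $p$ within distance $\epsilon$ of $\mathcal H$.

We say that $\mathcal H_0$ and $\mathcal H_1$ are *$k$-separated* if there are finitely many pairs $(T_m,f^m)$, with $|T_m|\le k$ and bounded Lipschitz label functions, such that

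$$\delta:=\inf_{Q\in\mathcal H_0,\,P\in\mathcal H_1}\ \max_m\big|t_P(T_m,f^m)-t_Q(T_m,f^m)\big|>0.$$

The associated test rejects when the vector of estimates $\hat t(T_m,f^m)$ is more than $\delta/2$, in maximum norm, from the set of its null values.

**Assumption 2.** The hypotheses $\mathcal H_0$ and $\mathcal H_1$ are dense. The quantities $E\|u\|$ and, for each $r$, $\sup_{\|v\|=1}E|v^\top w|^r$ are bounded over $\mathcal H_0\cup\mathcal H_1$.

**Theorem 3.** *Let Assumption 2 hold, let $k\ge0$, and suppose that*

$$p^{k/(k+1)}\ll n\ll p^{(k+1)/(k+2)}.\tag{3.3}$$

1. *If the hypotheses are $k$-separated, then for some $\epsilon>0$ the test above has Type I and Type II errors tending to zero uniformly over $\mathcal H_0^\epsilon(p)$ and $\mathcal H_1^\epsilon(p)$.*
2. *If they are not, then for every $\epsilon>0$ and every test, the two maximal errors over these sets sum to at least $1-o(1)$.*

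**Remark 1.** Robust testability does not change within the range (3.3). More observations make new hypotheses testable only when $n$ crosses the next threshold $p^{(k+1)/(k+2)}$.

## 4 Applications to non-sparse high-dimensional models

### 4.1 Linear hypotheses without prior knowledge of the covariance

Fix a unit vector $a$ and $\kappa>1$. Let $\mathcal C$ be the class of models (1.1) in which $E[x\varepsilon]=0$, $\|\beta\|\le1$, and the eigenvalues of $\Sigma=E[xx^\top]$ lie in $[1,\kappa]$. We also require $Ey^4\le K$ and $E(v^\top x)^4\le K$ for unit $v$, with a fixed $K\ge3(\kappa+1)^2$. Let $\mathsf T_m$ be the Chebyshev polynomial of degree $m$.

**Corollary 2.** *In the range (3.3),*

$$\inf_{\hat\theta}\sup_{\mathcal C}E|\hat\theta-a^\top\beta|\ \longrightarrow\ e_k:=\frac1{\mathsf T_{k+1}\big(\frac{\kappa+1}{\kappa-1}\big)}.$$

*The limit is attained by a linear combination of estimated path moments. It is unchanged if $\mathcal C$ is restricted to Gaussian models.*

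For $\kappa=3$, the error is $1/2$ when $n\ll p^{1/2}$. It falls to $1/7$ after $p^{1/2}$ and to $1/26$ after $p^{2/3}$.

### 4.2 Efficiency with prior knowledge of the covariance

Zhu and Bradic left open whether their test for known $\Sigma$ is efficient when $\beta$ is dense. Take a Gaussian design and errors $\mathcal N(0,\sigma_\varepsilon^2)$. After whitening and scaling $a$, the model is

$$y=\theta z+w^\top\gamma+\varepsilon,\qquad (z,w)\sim\mathcal N(0,I_{p+1}),\qquad\theta=a^\top\beta.$$

Keep $\sigma_\varepsilon>0$ and $\|\gamma\|$ fixed, and let $s^2=\sigma_\varepsilon^2+\|\gamma\|^2$.

**Corollary 3.** *Let $n\to\infty$ with $n\le p^{1-c}$, and fix $\eta>0$. For testing $\theta=g_0$ against $\theta=g_0+\eta s/\sqrt n$, the maximin power over the direction of $\gamma$ tends to $\Phi(\eta-z_\alpha)$. It is attained by the one-sided test based on the statistic of Zhu and Bradic,*

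$$\frac{\sum_i z_i(y_i-z_ig_0)}{\big\{\sum_i z_i^2(y_i-z_ig_0)^2\big\}^{1/2}}.$$

Their statistic is therefore efficient in this regime, and the least-squares benchmark variance $\sigma_\varepsilon^2$ cannot be attained when $\gamma\neq 0$.

### 4.3 Checking a Gaussian assumption along an unknown direction

Let $u=\pm1$ be a uniform class label and let $h=u+\xi$, with $\xi$ independent of $u$. Under the null, $\xi$ is standard normal, so (3.1) is the model of linear discriminant analysis. Under the alternative, $\xi$ has all moments, and its first non-Gaussian moment has order $m\ge2$ and excess $\Delta$.

Here $t^T=\prod_iE[h^{\deg(i)}\mid u_i]$. The smallest separating tree is the star with $m$ edges, and

$$D_n^2\sim\frac{\Delta^2\,n^{m+1}}{m!\,p^m}.$$

When the lower moments match, detecting skewness takes order $p^{3/4}$ observations and detecting excess kurtosis takes order $p^{4/5}$.

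## Discussions

When $p$ exceeds $n$ polynomially, the testability of a dense hypothesis reduces to a calculation with population tree moments.

The results have three limits. The polynomial gap between $n$ and $p$ is what keeps our expansions finite, so the case $p=n^{1+o(1)}$ is not covered. The exact power in Theorem 2 is proved for isotropic Gaussian noise outside the signal space, while for general laws Theorem 3 characterizes robust consistency only. Finally, hypotheses that refer to a particular basis or to the bulk spectrum of $\Sigma$ are generally not dense in our sense.

## References

Bradic, J., Fan, J. and Zhu, Y. (2022). Testability of high-dimensional linear models with nonsparse structures. *Ann. Statist.* 50.

Bubeck, S., Ding, J., Eldan, R. and Rácz, M. (2016). Testing for high-dimensional geometry in random graphs. *Random Structures Algorithms* 49.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Ann. Statist.* 45.

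Carlen, E. and Krée, P. (1991). $L^p$ estimates on iterated stochastic integrals. *Ann. Probab.* 19.

Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. Preprint.

Davidson, K. and Szarek, S. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, Vol. I.

Erdős, L., Péché, S., Ramírez, J., Schlein, B. and Yau, H.-T. (2010). Bulk universality for Wigner matrices. *Comm. Pure Appl. Math.* 63.

Hsieh, J.-T., Kane, D., Kothari, P., Li, J., Mohanty, S. and Tiegel, S. (2026). Rigorous implications of the low-degree heuristic. arXiv:2601.05850.

Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. arXiv:1805.01626.

Liptser, R. and Shiryaev, A. (2001). *Statistics of Random Processes I*. Springer.

Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

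Montanari, A. and Wein, A. (2025). Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. *Probab. Theory Related Fields* 191.

Nualart, D. and Peccati, G. (2005). Central limit theorems for sequences of multiple stochastic integrals. *Ann. Probab.* 33.

Peccati, G. and Tudor, C. (2005). Gaussian limits for vector-valued multiple stochastic integrals. *Séminaire de Probabilités* XXXVIII.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2.

Rush, C., Skerman, F., Wein, A. and Yang, D. (2023). Is it easier to count communities than find them? arXiv:2212.10872.

Schramm, T. and Wein, A. (2022). Computational barriers to estimation from low-degree polynomials. *Ann. Statist.* 50.

Skeja, A., Gutiérrez Espinoza, D., Skerman, F. and Wein, A. (2026). Sharp low-degree thresholds for planted-vs-planted testing. arXiv:2606.05266.

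Talagrand, M. (2011). *Mean Field Models for Spin Glasses*, Vol. I. Springer.

Valiant, P. (2011). Testing symmetric properties of distributions. *SIAM J. Comput.* 40.

Verzelen, N. and Gassiat, E. (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. *Bernoulli* 24.

Zhu, Y. and Bradic, J. (2018). Linear hypothesis testing in dense high-dimensional linear models. *J. Amer. Statist. Assoc.* 113. arXiv:1610.02987.

## A Supplementary Materials

### A.1 Proof of Theorem 1

**Lemma 1.** *Let $(u_i,w_i)$, $0\le i\le j$, be independent, each satisfying (2.2) at its vertex. Let $k$ be the integrand of (2.1). For every nonempty $A\subset V(T)$,*

$$\big\|E[k\mid(u_i,w_i)_{i\in A}]\big\|_2^2\le K^{j+1}p^{|A|-1}.$$

*Proof.* By Hölder's inequality, $E[f_i^2\prod_{l\le\deg(i)}(v_l^\top w_i)^2]\le K\prod_l\|v_l\|^2$ for all vectors $v_l$. Root $T$ at a vertex of $A$. For a non-root vertex $i\in A$, define recursively

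$$\zeta_i=f_i(u_i)\,w_i\prod_{l\text{ child of }i}w_i^\top\zeta_l.$$

For $i\notin A$, let $\zeta_i$ be this expression integrated over $(u_i,w_i)$. The vectors attached to the children are independent of one another and of $(u_i,w_i)$.

If $i\in A$, summing over coordinates gives $E\|\zeta_i\|^2\le pK\prod_lE\|\zeta_l\|^2$. If $i\notin A$, testing against a unit vector gives $\|\zeta_i\|^2\le K\prod_l\|\zeta_l\|^2$. The root contributes one more factor $K$. ∎

*Proof of Theorem 1.* Unbiasedness is clear. Let $m$ be the block size. The Hoeffding decomposition gives $\operatorname{Var}\hat t=\sum_{A\ne\emptyset}m^{-|A|}\|k_A\|_2^2$, where $k_A$ is the component of $k$ on $A$. By Lemma 1, each summand is at most $K^{j+1}m^{-1}(p/m)^{|A|-1}$. This bound is largest at $|A|=1$ or $|A|=j+1$. ∎

### A.2 Proof of Theorem 2

We first work in the setting that results from truncating $h$ and conditioning on the labels. Assume Assumption 1(i), and let $1\le b=p^{o(1)}$. Under each of two laws $\mathsf P$ and $\mathsf Q$, let $h_1,\dots,h_n$ be independent, not necessarily identically distributed, with $\|h_i\|\le b$.

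Put $\lambda=n/p\le p^{-c}$ and $q=p-d$. The letter $M$ denotes any quantity of the form $Cb^C$, with $C$ independent of $n$. In particular $M\lambda\to0$.

Let $X=(h_i^\top h_l/\sqrt p)_{i<l}$, and write $X^T=\prod_{e\in T}X_e$ for a tree $T$ with vertices in $\{1,\dots,n\}$. Let $G_{il}=h_i^\top h_l+g_i^\top g_l$ be the Gram matrix. Define

$$r_T=E_{\mathsf P}X^T-E_{\mathsf Q}X^T,\qquad\sigma_n^2=\sum_{1\le|T|\le J}r_T^2,$$

$$S=\sum_{1\le|T|\le J}r_T\big(k_T-E_{\mathsf Q}X^T\big),\qquad k_T=\prod_{e\in T}\frac{G_e}{\sqrt p}.\tag{A.1}$$

Then $E_{\mathsf Q}S=0$ and $E_{\mathsf P}S=\sigma_n^2$. Since $|r_T|\le Mp^{-|T|/2}$, every vertex $i$ satisfies

$$\sum_{T:\ i\in V(T),\ 1\le|T|\le J}r_T^2\le M\lambda.\tag{A.2}$$

**Lemma 2.** *If $\liminf\sigma_n>0$, then $(S-ES)/\sigma_n\to^d\mathcal N(0,1)$ under both laws.*

*Proof.* Let $k_{T,A}$ be the Hoeffding components of $k_T$. Components with different $A$ are orthogonal. For $|T|=j$, Lemma 1 gives $\|k_{T,A}\|_2^2\le Mp^{|A|-1-j}$. There are $O(n^{j+1-|A|})$ such trees whose vertex set contains $A$. Hence, for $1\le|A|\le j$,

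$$\Big\|\sum_{|T|=j,\ V(T)\supset A}r_Tk_{T,A}\Big\|_2^2\le M\lambda\sum_{|T|=j,\ V(T)\supset A}r_T^2 .$$

So the components with $A\ne V(T)$ contribute $o(\sigma_n)$ to $S-ES$ in $L^2$.

For the top components, define

$$k_T^\circ=p^{-j/2}\sum_{s}\ \prod_{e=\{i,l\}\in T}g_{i,s(e)}\,g_{l,s(e)},$$

where $s:T\to\{1,\dots,q\}$ ranges over injections. We claim that $\|k_T-k_T^\circ\|_2^2\le M/p$. Deleting the terms $h_i^\top h_l$ changes $k_T$ by at most $M/\sqrt p$ in $L^2$. Separating lengths from directions and removing leaves one at a time gives

$$E\prod_T(g_i^\top g_l)^2=q^{-j}\prod_iE\|g_i\|^{2\deg(i)}=q^j\big(1+O(1/q)\big).$$

In the coordinate expansion of $\prod_Tg_i^\top g_l$, the monomials with injective $s$ are orthonormal and orthogonal to the others. There are $q^j(1+O(1/q))$ of them, which proves the claim.

The variable $k_T^\circ$ is its own top component, and each vertex set carries boundedly many trees. Thus $S-ES=\sum_Tr_Tk_T^\circ+o(\sigma_n)$ in $L^2$.

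After division by $\sigma_n$, the last sum has the form $\sum_Hc_H\prod_{(i,s)\in H}g_{is}$. Here $H$ ranges over connected subgraphs, with at most $2J$ edges, of the complete bipartite graph on rows and columns. We have $\sum c_H^2\to1$. Also $\iota:=\max_v\sum_{H\ni v}c_H^2\to0$, by (A.2) for rows and by symmetry for columns.

A sum of boundedly many Wiener chaoses with variance tending to one is asymptotically standard normal if all contractions of each kernel tend to zero (Nualart and Peccati, 2005; Peccati and Tudor, 2005). Up to a constant, the norm of a contraction is the Frobenius norm of $\mathbf c\mathbf c^\top$, where $\mathbf c(A,B)=c_{A\cup B}$ for disjoint nonempty edge sets of prescribed sizes. The Frobenius norm of $\mathbf c$ is bounded, so it suffices to show $\|\mathbf c\|\to0$.

If $A\cup B$ is connected, then $A$ and $B$ share a vertex. Hence

$$|x^\top\mathbf cy|\le C\sqrt\iota\sum_v\Big(\sum_{A\ni v}x_A^2\Big)^{1/2}\Big(\sum_{B\ni v}y_B^2\Big)^{1/2}\le C\sqrt\iota\,\|x\|\|y\|.\qquad∎$$

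Lemmas 3–6 concern the auxiliary Gaussian model

$$Y_t=tX+B_t,\qquad0\le t\le1,$$

where $B$ is an independent standard Brownian motion indexed by the pairs $i<l$. Let $\mathcal F_t$ be the filtration of $Y$. A square-integrable functional $\Lambda$ of the path has *degree at most $D$* if $\psi(x)=E\Lambda((tx+B_t)_t)$ is a polynomial of degree at most $D$.

**Lemma 3.** *Suppose that $\limsup\sigma_n\le\sigma<\infty$. For fixed $D$, uniformly over $\Lambda$ of degree at most $D$,*

$$|E_{\mathsf P}\Lambda|\le\big(e^{\sigma^2/2}+o(1)\big)(E_{\mathsf Q}\Lambda^2)^{1/2}.$$

*The same holds with $\mathsf P$ and $\mathsf Q$ exchanged.*

*Proof.* Regard a multi-index $\gamma$ as a multigraph, and expand

$$\frac{E_{\mathsf P}e^{\theta^\top X}}{E_{\mathsf Q}e^{\theta^\top X}}=\sum_\gamma\rho_\gamma\frac{\theta^\gamma}{\gamma!}.$$

Equivalently,

$$E_{\mathsf P}X^\gamma=\sum_{\gamma'\le\gamma}\binom\gamma{\gamma'}\rho_{\gamma'}E_{\mathsf Q}X^{\gamma-\gamma'}.\tag{A.3}$$

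This recursion gives $|\rho_\gamma|\le Mp^{-|\gamma|/2}$ for bounded $|\gamma|$. By linearity it also gives $E_{\mathsf P}\psi(X)=\sum_{|\gamma|\le D}\rho_\gamma E_{\mathsf Q}\partial^\gamma\psi(X)/\gamma!$.

By the Cameron–Martin formula, $\partial^\gamma\psi(x)=E[\Lambda((tx+B_t)_t)H_\gamma(B_1)]$, where $H_\gamma$ is the Hermite polynomial with $EH_\gamma(B_1)^2=\gamma!$. The Cauchy–Schwarz inequality yields

$$(E_{\mathsf P}\Lambda)^2\le E_{\mathsf Q}\Lambda^2\sum_{|\gamma|\le D}\frac{\rho_\gamma^2}{\gamma!}.$$

By independence, $\rho_\gamma$ factorizes over connected components. The last sum is therefore at most $\exp(\sum\rho_\gamma^2)$, with $\gamma$ ranging over nonempty connected multigraphs of size at most $D$.

A connected multigraph that is not a tree has no more vertices than edges, so these contribute at most $M\lambda$. Trees with more than $J$ edges contribute at most $Mn\lambda^{J+1}\to0$. For any other tree, (A.3) and factorization give

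$$|\rho_T-r_T|\le M\sum_{T'}|\rho_{T'}|\,p^{-(|T|-|T'|)/2},$$

where $T'$ ranges over the nonempty proper subtrees of $T$. Each $T'$ lies in $O(n^{j-|T'|})$ trees with $j$ edges. Thus

$$\sum_{|T|=j}(\rho_T-r_T)^2\le M\lambda\sum_{1\le|T'|<j}\rho_{T'}^2.$$

Induction on $j$ gives $\sum_{1\le|T|\le J}\rho_T^2=\sigma_n^2+o(1)$. ∎

We next show that the posterior mean of $X$ is almost a polynomial of bounded degree. Fix $t\in[0,1]$. For $i\ne l$ put

$$\xi^{(1)}_{il}=Y_{t,\{i,l\}}/\sqrt p,\qquad\xi^{(2)}_{il}=1/p,$$

and set both to zero for $i=l$. Fix two root indices $i_1\ne i_2$. A *term* is a random variable

$$\Xi=\sum_{i_3,\dots,i_m=1}^nf_{\mathbf i}(h_{i_1},\dots,h_{i_m})\prod_{l=3}^m\xi^{(\tau_l)}_{i_{\mathrm{pa}(l)},\,i_l}.$$

Here $m\ge2$ is bounded, $\mathrm{pa}(l)<l$, $\tau_l\in\{1,2\}$ and $|f_{\mathbf i}|\le M$. Indices may repeat. The *order* of the term is $\omega=\sum_l\tau_l$.

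**Lemma 4.** *For every fixed $r$, a term of order $\omega$ satisfies $\|\Xi\|_r\le M\lambda^{\omega/2}$ under both laws.*

*Proof.* Write $\xi^{(1)}=B_t/\sqrt p+tX/\sqrt p$. The second summand is $\xi^{(2)}$ times a function of $h$ bounded by $b^2$, so it produces terms of higher order. We may thus replace $Y_t$ by $B_t$.

Take $r$ even, condition on $h$, and expand $E\,\Xi^r$ by Wick's formula. Paired factors must lie on the same edge. The resulting graph therefore has at most $r\omega/2$ distinct edges. Each of its vertices is connected to a root, so it has at most $r\omega/2$ non-root vertices. There are $O(n^{r\omega/2})$ contributing index choices, and each contributes at most $Mp^{-r\omega/2}$. ∎

**Lemma 5.** *Let $m_t^{\mathsf P}=E_{\mathsf P}[X\mid\mathcal F_t]$. There is a vector $F_t^{\mathsf P}$ of polynomials in $(t,Y_t)$, of degree bounded in $n$, with the following property. For every fixed $r$ and all large $n$, uniformly in $t$,*

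$$\|m_t^{\mathsf P}-F_t^{\mathsf P}\|_{L^r(\mathsf P)}\le p^{-2},\qquad\|F_t^{\mathsf P}\|_{L^r(\mathsf P)}+\|F_t^{\mathsf P}\|_{L^r(\mathsf Q)}\le p.$$

*The same holds with $\mathsf P$ and $\mathsf Q$ exchanged.*

*Proof.* Call a variable negligible if each of its $L^r(\mathsf P)$ norms is $O(p^{-4})$. We claim that, for every term $\Xi$, the variable $E_{\mathsf P}[\Xi\mid\mathcal F_t]$ is a negligible variable plus boundedly many terms whose weights do not depend on $h$.

We use downward induction on the order. For $\omega\ge10/c$, Lemma 4 shows that $\Xi$ itself is negligible. For smaller $\omega$, decompose the weights under the prior:

$$f_{\mathbf i}=Ef_{\mathbf i}+\sum_{l=1}^mf_{\mathbf i,l},\qquad f_{\mathbf i,l}=E[f_{\mathbf i}\mid h_{i_1},\dots,h_{i_l}]-E[f_{\mathbf i}\mid h_{i_1},\dots,h_{i_{l-1}}].$$

The constants $Ef_{\mathbf i}$ give a term of the required kind. The function $f=f_{\mathbf i,l}$ integrates to zero over the prior of $h_v$, where $v=i_l$.

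Given $\mathcal F_t$ and all the other $h_j$, the density of $h_v$ relative to its prior is proportional to $e^{s_v(x)}$, where

$$s_v(x)=\sum_j\Big\{\xi^{(1)}_{vj}\,x^\top h_j-\frac t2\,\xi^{(2)}_{vj}\,(x^\top h_j)^2\Big\}.$$

Let $s_v^*=\sup_{\|x\|\le b}|s_v(x)|$. Since $\sum_{j\ne v}B_{t,\{v,j\}}h_j$ is Gaussian given $h$, we have $\|s_v^*\|_r\le M\sqrt\lambda$.

Consider the function $\epsilon\mapsto\int fe^{\epsilon s_v}\big/\int e^{\epsilon s_v}$, with integrals over the prior of $h_v$. It vanishes at zero. Its $k$th derivative is the joint cumulant of $f$ and $k$ copies of $s_v$ under the tilted law, and so is bounded by $M(s_v^*)^k$. Taylor's theorem gives

$$E_{\mathsf P}\big[f\mid\mathcal F_t,(h_j)_{j\ne v}\big]=\sum_{k=1}^{K-1}\frac{\operatorname{cum}(f,s_v,\dots,s_v)}{k!}+O\big(M(s_v^*)^K\big),$$

where the cumulants are taken under the prior.

Insert this into $E_{\mathsf P}[\Xi\mid\mathcal F_t]$ by the tower property. By multilinearity, the $k$th cumulant attaches $k$ new indices to $i_l$. It produces boundedly many terms of order at least $\omega+k$, to which the induction hypothesis applies. The remainders have total $L^r$ norm at most $Mn^m\lambda^{K/2}$. They are negligible for $K\ge2(m+5)/c$, a choice that does not depend on $r$. This proves the claim.

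Apply the claim to $\Xi=h_{i_1}^\top h_{i_2}$ and divide by $\sqrt p$. Each coordinate of $F_t^{\mathsf P}$ has error $O(p^{-4})$. By Lemma 4, its norm is at most $M/\sqrt p$ under both laws. There are fewer than $n^2$ coordinates, so both bounds follow. ∎

**Lemma 6.** *Suppose that $\limsup\sigma_n\le\sigma<\infty$. For all uniformly bounded functionals $\phi_n$ of $Y$,*

$$E_{\mathsf P}\phi_n\le e^{\sigma^2/2}(E_{\mathsf Q}\phi_n^2)^{1/2}+o(1).\tag{A.4}$$

*Proof. Step 1: a polynomial log-likelihood ratio.* We use the innovations theorem (Liptser and Shiryaev, 2001, Chapter 7). Under $\mathsf P$, the process $B_t^{\mathsf P}=Y_t-\int_0^tm^{\mathsf P}_sds$ is an $\mathcal F_t$-Brownian motion. The law of $Y$ is equivalent to Wiener measure, with density $\exp(\int m^{\mathsf P}\cdot dY-\frac12\int\|m^{\mathsf P}\|^2dt)$.

Let $Z^{\mathsf P}$ be the same expression with $F^{\mathsf P}$ in place of $m^{\mathsf P}$. The ratio of $Z^{\mathsf P}$ to the true density is

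$$\exp\Big(\int(F^{\mathsf P}-m^{\mathsf P})\cdot dB^{\mathsf P}-\frac12\int\|F^{\mathsf P}-m^{\mathsf P}\|^2dt\Big).$$

It has mean at most one, and by Lemma 5 it tends to one in probability. Hence it tends to one in $L^1(\mathsf P)$. The same holds for $Z^{\mathsf Q}$ under $\mathsf Q$.

Put $\ell=\log(Z^{\mathsf P}/Z^{\mathsf Q})$. For fixed $x$ and uniformly bounded $\psi_n$, it follows that

$$E_{\mathsf P}[\psi_n1\{\ell\le x\}]=E_{\mathsf Q}[\psi_ne^\ell1\{\ell\le x\}]+o(1).\tag{A.5}$$

*Step 2: moments of $\ell$.* Define

$$\Delta=F^{\mathsf P}-F^{\mathsf Q},\qquad V=\int\|\Delta\|^2dt,\qquad N^{\mathsf P}=\int\Delta\cdot dB^{\mathsf P},\qquad N^{\mathsf Q}=\int\Delta\cdot dB^{\mathsf Q}.$$

Let $\Lambda=\ell+V/2=\int\Delta\cdot(dY-F^{\mathsf Q}dt)$. By Lemma 5, up to errors that vanish in every $L^r$,

$$\Lambda=N^{\mathsf Q}\ \text{ under }\mathsf Q,\qquad\Lambda=N^{\mathsf P}+V\ \text{ under }\mathsf P.$$

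On the path $tx+B_t$, both $\ell$ and $V$ are polynomials in $x$ of bounded degree, and their coefficients have all moments. So Lemma 3 applies to every fixed polynomial in $(\ell,V)$.

For even $r$, let $v_r<\infty$ be the larger of the $L^r$ norms of $V$ under the two laws. A continuous martingale satisfies $\|N\|_{2r}\le C\sqrt r\,\|\langle N\rangle\|_r^{1/2}$, with an absolute constant $C$ (Carlen and Krée, 1991). Lemma 3 applied to $\Lambda^r$ now gives, for large $n$,

$$\|V\|_{L^r(\mathsf P)}\le(2e^{\sigma^2/2})^{1/r}\|\Lambda\|_{L^{2r}(\mathsf Q)}+\|N^{\mathsf P}\|_{L^r(\mathsf P)}+o(1)\le C_\sigma\sqrt{rv_r}+o(1).$$

The same bound holds with the laws exchanged. Thus $\limsup v_r\le C_\sigma^2r$. Consequently $\limsup\|\ell\|_r\le C'_\sigma r$ under both laws.

*Step 3: passage to the limit.* Along a subsequence, the two laws of $\ell$ converge with all their moments. By Step 2, the limits $\nu_{\mathsf P}$ and $\nu_{\mathsf Q}$ have an exponential moment. Polynomials are therefore dense in $L^2(\nu_{\mathsf P}+\nu_{\mathsf Q})$. By Lemma 3, every $g$ in this space satisfies

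$$\int g\,d\nu_{\mathsf P}\le e^{\sigma^2/2}\|g\|_{L^2(\nu_{\mathsf Q})}.$$

Take $g(s)=e^s1\{s\le x\}$, where $x$ is not an atom of either limit. By (A.5), $\int g\,d\nu_{\mathsf P}=\int g^2d\nu_{\mathsf Q}$. Hence $\|g\|_{L^2(\nu_{\mathsf Q})}\le e^{\sigma^2/2}$. Using (A.5) again, with the Cauchy–Schwarz inequality,

$$E_{\mathsf P}\phi_n\le e^{\sigma^2/2}(E_{\mathsf Q}\phi_n^2)^{1/2}+\|\phi_n\|_\infty\,\nu_{\mathsf P}(x,\infty)+o(1).$$

Let $x\to\infty$. Every subsequence has a further subsequence of this kind, so (A.4) follows. ∎

The last lemma connects the Gram matrix to the Gaussian model. Let $\Gamma$ be an $n\times n$ GOE matrix, with variance one off the diagonal and two on it.

**Lemma 7.** *Let $W=(g_i^\top g_l)_{i,l\le n}$ and fix $\delta\in(0,1)$. There is a random symmetric matrix $N$, independent of $\Gamma$, such that*

$$\mathrm{TV}\big((W-qI)/\sqrt q,\ N+\sqrt\delta\,\Gamma\big)\to0.$$

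*Proof.* Give symmetric matrices the inner product $\frac12\operatorname{tr}(AA')$, so that $\Gamma$ is standard Gaussian. Let $\Gamma_s$ be the associated Brownian motion. Put $\epsilon=\sqrt{n/q}$, $R=7/(1-\delta)$ and $\tau_j(A)=\operatorname{tr}(A^j)/n$. Let $\varphi$ be the density of $(W-qI)/\sqrt{nq}$.

With probability tending to one, this matrix has norm at most $3$ and $\sup_{s\le1}\|\Gamma_s\|\le3\sqrt n$. This follows from the norm bounds of Davidson and Szarek (2001) and Lévy's inequality.

The density $\varphi(A)$ is proportional to $\det(I+\epsilon A)^{(q-n-1)/2}e^{-q\epsilon\operatorname{tr}A/2}$. On $\|A\|\le R+4$ we therefore have

$$n^{-2}\log\varphi=\text{const}-\frac{\tau_2}4+\sum_{k=1}^K\frac{(-\epsilon)^k}2\Big\{\Big(1+\frac1n\Big)\frac{\tau_k}k-\frac{\tau_{k+2}}{k+2}\Big\}+O(\epsilon^{K+1}).\tag{A.6}$$

Fix $K$ so large that $n^2\epsilon^{K+1}\to0$.

*Step 1: solving the heat equation backwards.* For $\varphi_t=e^{n^2L_t}$, the equation $\partial_t\varphi_t=\Delta\varphi_t/(2n)$ reads

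$$\partial_tL=\frac1{2n}\Delta L+\frac n2\langle\nabla L,\nabla L\rangle.$$

Direct calculation gives

$$n\nabla\tau_j=2jA^{j-1},\qquad n\langle\nabla\tau_i,\nabla\tau_j\rangle=2ij\,\tau_{i+j-2},\qquad\frac{\Delta\tau_j}n=j\sum_{l=0}^{j-2}\Big(\tau_l\tau_{j-2-l}+\frac{\tau_{j-2}}n\Big).$$

Assign degree $j$ to $\tau_j$. On formal polynomials in the $\tau_j$, the operations $\Delta/n$ and $n\langle\nabla\cdot,\nabla\cdot\rangle$ lower the total degree by two. Their coefficients are bounded in $n$.

Set $L_t=\sum_{k=0}^K\epsilon^kL_t^k$, where $L_t^0=-\tau_2/(4t)+c(t)$ is the Gaussian solution. For $k\ge1$, require

$$\partial_tL^k=\frac{\Delta L^k}{2n}-\frac{\langle A,\nabla L^k\rangle}t+\frac n2\sum_{0<l<k}\langle\nabla L^l,\nabla L^{k-l}\rangle,$$

with all values at $t=1$ taken from (A.6). These are successive linear differential equations on the polynomials of degree at most $k+2$. They have solutions on $[1-\delta,1]$ with bounded coefficients.

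Thus there is $\eta\to0$ such that, for $\|A\|\le R+4$ and $t\in[1-\delta,1]$,

$$\Big|\partial_t\varphi_t-\frac{\Delta\varphi_t}{2n}\Big|\le\eta\varphi_t,\qquad\Big|\log\frac{\varphi_1}\varphi\Big|\le\eta,\qquad\Big\|n\nabla L_t+\frac At\Big\|=O(\epsilon).$$

*Step 2: recovering $\varphi$ by convolution.* Let $U_s=A+\Gamma_s/\sqrt n$, and let $\zeta_r$ be its exit time from the ball of radius $r$. For $\|A\|<r\le R+4$, Itô's formula and Girsanov's theorem give

$$E_A[\varphi_{1-\delta}(U_\delta);\ \zeta_r>\delta]=e^{O(\eta)}\varphi(A)\,\tilde P_A(\zeta_r>\delta).\tag{A.7}$$

Under $\tilde P_A$, the process has drift $n\nabla L_{1-s}(U_s)=-U_s/(1-s)+O(\epsilon)$ until it exits. If $\|A\|\le3$, Gronwall's inequality bounds its norm by $(6+o(1))/(1-\delta)<R$, with probability $1-o(1)$ uniformly in $A$.

Let $\nu$ be the measure with density $\varphi_{1-\delta}1\{\|A\|\le R\}$. By (A.7) with $r=R$, the convolution of $\nu$ with the law of $\sqrt{\delta/n}\,\Gamma$ has density at least $(1-o(1))\varphi$ on $\{\|A\|\le3\}$.

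It remains to bound the total mass of $\nu$. The killed heat kernel is symmetric, so (A.7) with $r=R+4$ gives

$$(1-o(1))\int d\nu\le\int P_A(\zeta_{R+4}>\delta)\,\nu(dA)\le\int_{\|A\|<R+4}E_A[\varphi_{1-\delta}(U_\delta);\ \zeta_{R+4}>\delta]\,dA\le1+o(1).$$

Let $N/\sqrt n$ have law $\nu$, normalized. Then $(N+\sqrt\delta\,\Gamma)/\sqrt n$ has density at least $(1-o(1))\varphi$ on a set of $\varphi$-probability $1-o(1)$. ∎

*Proof of Theorem 2.* Averaging a test over rotations shows that $\pi_n(\alpha)$ is the Neyman–Pearson power for $\bar Q_n$ against $\bar P_n$. For this pair, the labels and the Gram matrix are sufficient.

*Truncation and conditioning.* By Assumption 1(iii) and a diagonal argument, there is $b=p^{o(1)}$ such that $\|h\|>b$ has probability $O(p^{-r})$ for every $r$, under both laws. Replace $h$ by $h1\{\|h\|\le b\}$. This changes the sample laws by $o(1)$ in total variation. By Hölder's inequality it changes $D_n$ by $o(1)$. Passing to a subsequence, assume that $D_n\to\sigma\in[0,\infty]$.

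Given the labels, we are in the setting of the lemmas, with $r_T=p^{-|T|/2}(t_P^T-t_Q^T)$. Counting trees gives $E\sigma_n^2=(1+o(1))D_n^2$. The variables $r_T$ of vertex-disjoint trees are independent, so (A.2) gives $\operatorname{Var}(\sigma_n^2)\le M\lambda E\sigma_n^2$. Hence $\sigma_n\to\sigma$ in probability.

The lemmas hold along every label sequence on which $\sigma_n\to\sigma$. They therefore hold uniformly on suitable label sets of probability tending to one.

*Attainment.* If $\sigma>0$, Lemma 2 shows that the test $S>z_\alpha\sigma_n$ has size $\alpha+o(1)$ and power $\Phi(\sigma-z_\alpha)+o(1)$. Multiplying the test by $1-o(1)$ makes its level at most $\alpha$. If $\sigma=0$, use the constant test. This also settles the case $\sigma=\infty$.

*Converse.* Let $\sigma<\infty$, condition on the labels, and fix $\delta<1$. By Lemma 7, $G$ is within $o(1)$ in total variation of a randomization of

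$$\big(h_i^\top h_l/\sqrt{\delta q}+\Gamma_{il}\big)_{i\le l}.$$

The randomization is the same under both hypotheses. The diagonal means have squared norm at most $M\lambda$, so the diagonal can be replaced by pure noise at a further cost of $o(1)$.

The off-diagonal entries form $Y_1$ in the Gaussian model, with $h$ multiplied by $(p/(\delta q))^{1/4}$. This scaling multiplies $\sigma_n^2$ by at most $\delta^{-J}+o(1)$. Apply Lemma 6. Jensen's inequality carries (A.4) through the randomization and through the integration over the labels. Letting $\delta\uparrow1$, we obtain

$$E_{\bar P_n}\phi_n\le e^{\sigma^2/2}(E_{\bar Q_n}\phi_n^2)^{1/2}+o(1)\tag{A.8}$$

for all uniformly bounded statistics $\phi_n$.

Now let $\phi_n$ be tests of level $\alpha$. Along a subsequence, $(S,\phi_n)$ converges in law to $\nu_1$ under $\bar P_n$ and to $\nu_0$ under $\bar Q_n$. If $\sigma=0$, replace $S$ by zero here. Applying (A.8) to bounded continuous functions of the pair shows that $\nu_1$ has a density $L$ with respect to $\nu_0$, and that $\int L^2d\nu_0\le e^{\sigma^2}$.

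By Lemma 2, the limits of $S$ are $\mathcal N(\sigma^2,\sigma^2)$ and $\mathcal N(0,\sigma^2)$. Hence $E_{\nu_0}[L\mid S]=e^{S-\sigma^2/2}$, whose second moment already equals $e^{\sigma^2}$. It follows that $L=e^{S-\sigma^2/2}$. The Neyman–Pearson lemma bounds the limiting power by $\Phi(\sigma-z_\alpha)$.

Finally, $\mathrm{TV}(\bar P_n,\bar Q_n)=\sup_\alpha\{\pi_n(\alpha)-\alpha\}$, and $\pi_n$ is monotone. This gives the second formula. ∎

### A.3 Proof of Theorem 3

For the impossibility statement we must turn approximate agreement of moments into exact agreement.

**Lemma 8.** *Let $P_m$ satisfy the moment bounds of Assumption 2 and have labels in a fixed finite set. Suppose that all their tree moments with at most $k$ edges converge. Then, along a subsequence and after embedding each $P_m$ as in (3.1), there are laws $P_m'$ with $\operatorname{dist}_k(P_m,P_m')\to0$ whose tree moments with at most $k$ edges equal the limits. Each $P_m'$ has all moments finite.*

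*Proof.* Let $R$ be a rooted tree with a label value assigned to every vertex. Write $u_R$ for the value at the root and $R_1,R_2,\dots$ for the branches. Define recursively

$$\phi_R(u,w)=1\{u=u_R\}\prod_lw^\top v_{R_l},\qquad v_R=E[\phi_R(u,w)\,w].$$

The tree moments with at most $k$ edges are linear combinations of the numbers $E\phi_R$, where $R$ has at most $k+1$ vertices. They involve only the vectors $v_R$ for which $R$ has at most $k$ vertices. The number $N$ of these vectors does not depend on $m$.

After embedding and rotating, write $w=(h,\tilde w)$ with $h\in\mathbb R^N$, so that all these vectors lie in the first $N$ coordinates. Then $\phi_R$ depends only on $(u,h)$. Moreover $E[\phi_R\tilde w]=0$ when $R$ has at most $k$ vertices.

Along a subsequence, $(u,h)$ converges in law, with all moments, to some $(u',h')$. Couple them so that $u=u'$ with probability tending to one and $h-h'\to0$ in every $L^r$. Let $\phi_R'$ and $v_R'$ be the functions and vectors of the limit law. By induction on $R$, the vectors converge and $\phi_R(u,h)-\phi_R'(u',h')\to0$ in $L^2$. For $R$ with at most $k$ vertices, this gives

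$$\|E[\phi_R'\tilde w]\|\le\|\phi_R'-\phi_R\|_2\sup_{\|v\|=1}\|v^\top\tilde w\|_2\to0.$$

Let $\Pi$ be the $L^2$ projection onto the span of these $\phi_R'(u',h')$. This is a fixed finite-dimensional space of functions with all moments. Hence $\sup_{\|v\|=1}\|v^\top\Pi\tilde w\|_{2k+2}\to0$.

Let $P_m'$ be the law of $(u',(h',\tilde w-\Pi\tilde w))$. Its distance from $P_m$ tends to zero. By induction on $R$, its vectors are exactly $(v_R',0)$ for $R$ with at most $k$ vertices. Its tree moments with at most $k$ edges are therefore those of the limit law. ∎

*Proof of Theorem 3.* (1) Tree moments are uniformly continuous in $\operatorname{dist}_k$, independently of the dimension. To see this, change the law at one vertex at a time. Integrating out the branches at that vertex gives vectors $\zeta_l$ of bounded norm, as in Lemma 1. At distance $\epsilon\le1$, Hölder's inequality shows that $E[f(u)\prod_lw^\top\zeta_l]$ changes by at most $C\sqrt\epsilon$.

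Choose $\epsilon$ so that the separating moments change by less than $\delta/4$. Theorem 1 and Chebyshev's inequality complete the proof.

(2) Fix $\epsilon>0$. The labels are uniformly tight. We can therefore choose a finite Lipschitz partition of unity $(\chi_l)$ and distinct points $(c_l)$ with the following property: rounding $u$ to $\bar u=c_l$ with probability $\chi_l(u)$ gives $E(\|u-\bar u\|\wedge1)\le\epsilon/2$ throughout both hypotheses. The tree moments of a rounded law are linear combinations of the original moments with label functions in $\{\chi_l\}$.

This finite family of moments does not separate the hypotheses. So there are $P_m\in\mathcal H_1$ and $Q_m\in\mathcal H_0$ whose rounded moments with at most $k$ edges have the same limits. Apply Lemma 8 to both rounded sequences, fix a large $m$, and embed the two resulting laws in a common dimension $d$.

We obtain fixed laws $P'\in\mathcal H_1^\epsilon(d)$ and $Q'\in\mathcal H_0^\epsilon(d)$. They have the same label distribution, and $t_{P'}^T=t_{Q'}^T$ for $|T|\le k$. All their embeddings lie in $\mathcal H_1^\epsilon(p)$ and $\mathcal H_0^\epsilon(p)$, respectively. By (3.3), $D_n^2=O(n^{k+2}/p^{k+1})\to0$. Theorem 2 shows that the two mixtures have total variation distance $o(1)$. ∎

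### A.4 Proofs of Corollaries 2 and 3

*Proof of Corollary 2.* Let

$$r(s)=e_k\,\mathsf T_{k+1}\Big(\frac{\kappa+1-2s}{\kappa-1}\Big).$$

Then $r(0)=1$ and $|r|\le e_k$ on $[1,\kappa]$. Write $1-r(s)=\sum_{j=0}^kc_js^{j+1}$. We have

$$a^\top\Sigma^{j+1}\beta=E\big[(a^\top x_0)(x_0^\top x_1)\cdots(x_{j-1}^\top x_j)\,y_j\big].$$

This is a path moment with $j$ edges, with all of $x$ used as the feature vector. Condition (2.2) follows from the fourth-moment bounds. Combine the estimates of these moments with the weights $c_j$. The bias is $|a^\top r(\Sigma)\beta|\le e_k$, and the variance tends to zero by Theorem 1.

For the lower bound, let $1=s_0<\dots<s_{k+1}=\kappa$ satisfy $r(s_i)=(-1)^ie_k$. Let $l_i$ be the Lagrange weights that recover the value at zero of a polynomial of degree at most $k+1$ from its values at the $s_i$. The sign of $l_i$ is $(-1)^i$, so $1=r(0)=e_k\sum_i|l_i|$. In $\mathbb R^{k+2}$ define

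$$\Sigma=\operatorname{diag}(s_i),\qquad a_i=\sqrt{e_k|l_i|},\qquad\beta_i=(-1)^ia_i.$$

Then $\|a\|=\|\beta\|=1$, $a^\top\beta=e_k$, and

$$a^\top\Sigma^j\beta=0\qquad(1\le j\le k+1).\tag{A.9}$$

Take $x\sim\mathcal N(0,\Sigma)$ and an independent $\varepsilon\sim\mathcal N(0,1)$. Let $y=x^\top\beta+\varepsilon$ under $P$ and $y=-x^\top\beta+\varepsilon$ under $Q$. Put $z=a^\top x$, $u=(y,z)$ and $h=\Pi x\in a^\perp$, where $\Pi=I-aa^\top$. By (A.9), $y$ and $z$ are independent, so the label laws agree.

Given $u$, the vector $h$ is Gaussian with mean $zm_1\pm ym_2$ and covariance $C$, where

$$m_1=\frac{\Pi\Sigma a}{Ez^2},\qquad m_2=\frac{\Sigma\beta}{Ey^2},\qquad C=\Pi\Sigma\Pi-Ez^2\,m_1m_1^\top-Ey^2\,m_2m_2^\top.$$

For $i\le k$, the space $\mathcal K_i=\operatorname{span}(\Sigma\beta,\dots,\Sigma^i\beta)$ is orthogonal to $a$ and to $\Sigma a$, by (A.9). It is therefore orthogonal to $m_1$, and $C\mathcal K_i\subset\mathcal K_{i+1}$. Hence $m_1^\top C^{j-1}m_2=0$ for $1\le j\le k$.

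Wick's formula writes a conditional tree moment as a sum of products over paths. A path with $j$ edges and endpoints $i,l$ contributes

$$(z_im_1\pm y_im_2)^\top C^{j-1}(z_lm_1\pm y_lm_2).$$

For $j\le k$ this does not depend on the sign. Thus $t_P^T=t_Q^T$ for $|T|\le k$, and $D_n\to0$.

Identify the vector $a$ above with the given loading vector. All embeddings of the two models then lie in $\mathcal C$, and their targets are $e_k$ and $-e_k$. By Theorem 2, every estimator has maximal risk at least $e_k\{1-\mathrm{TV}(\bar P_n,\bar Q_n)\}\to e_k$. ∎

*Proof of Corollary 3.* The model has the form (3.1), with $u=(y,z)$, $h\sim\mathcal N(0,1)$ and $y=\theta z+\|\gamma\|h+\varepsilon$. Given $u$,

$$h\sim\mathcal N\big(\|\gamma\|(y-\theta z)/s^2,\ \sigma_\varepsilon^2/s^2\big).$$

Let $Q$ be the null law and $P$ the alternative. Let $P'$ have the label distribution of $P$ and the conditional distribution of $Q$.

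Under $P$ and $P'$, the conditional laws of $h$ differ by a shift of $\|\gamma\|\eta z/(s\sqrt n)$. Hence $\|t_P^T-t_{P'}^T\|_2=O(n^{-1/2})$, and $D_n^2=O(n/p)$ for this pair. By Theorem 2, we may replace $\bar P_n$ by $\bar P'_n$.

For testing $\bar Q_n$ against $\bar P_n'$, the labels are sufficient. They follow the simple regression $y=\theta z+\mathcal N(0,s^2)$, in which the best power tends to $\Phi(\eta-z_\alpha)$. By the central limit theorem and the law of large numbers, the stated statistic tends to $\mathcal N(0,1)$ under the null and to $\mathcal N(\eta,1)$ under the alternative. ∎
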